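\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fB}{\mathfrak B}
\newcommand{\Mb}{\overline M}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Tot}{\mathrm{Tot}\,}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}}
\newcommand{\pf}{\medskip\noindent{\it Proof.} }
\newcommand{\qed}{\hfill$\Box$}

\begin{document}

\title{\bf Polynomial curves meeting a cone\\ and the mirror principle for arbitrary projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
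\maketitle

\begin{abstract}
Let $X\subset\PP^N$ be any smooth projective variety. The vector-valued polynomials that take values in the affine cone over $X$ at $k$ moving points form an affine variety $Y_k$ with an action of a two-dimensional torus. We prove that the multidegrees of the $Y_k$ serve as Euler data for $X$. The series built from them, in the way the hypergeometric series of the quintic is built, lies on the Givental cone of $X$ twisted by its normal bundle. We assume no positivity, and no presentation of $X$ as a complete intersection, a zero locus or a GIT quotient. With marked points added, these classical intersection numbers determine all genus zero descendant invariants of $X$ with even insertions. For a Calabi--Yau manifold, the $J$-function is a limit of the series after a mirror map. The main step is to show that virtual classes and closures of the loci of irreducible curves give the same Givental cone. Two examples are worked out, the second by localization on a Quot-scheme.
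\end{abstract}

\section*{0. Introduction and outline.}

{\bf Introduction.}

\medskip\noindent
Lian, Liu, Liu and Yau [LLLY] made the Mirror Principle of [LLY] explicit for Grassmannians. They used a Quot-scheme as a smooth model for the image of the graph space in the linear sigma model, and computed the Euler classes of the normal bundles to its $S^1$-fixed components. The larger aim of that program is a mirror formula for every projective manifold. Formulas are now known for toric complete intersections [Gi1, LLY, Wa], for Grassmannians [BCK], and for zero loci in linear GIT quotients [CK, We]. Further theorems treat projective bundles, flag bundles and blow-ups in terms of the base and the centre [IK, CKo, Ir].

All of these start from a special presentation of the target. The equations of a general $X\subset\PP^N$ have syzygies, so the space of polynomial curves in its cone has no natural perfect obstruction theory. To our knowledge, no series has been available for such $X$ to play the role of the hypergeometric series.

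In this article we construct one. Let $\widehat X\subset\C^{N+1}$ be the cone over $X$. Let $Y_k$ be the closure of the set of pairs $(g,x)$ such that $g(t)$ is a monic polynomial with $k$ distinct roots, $x(t)$ is a $\C^{N+1}$-valued polynomial of degree less than $k$, and $x$ takes values in $\widehat X$ at the roots of $g$. Let $P_k(\kappa,z)$ be the multidegree of $Y_k$. It can be computed from the ideal of $X$ by Gr\"obner bases. Put
\[
 I\;=\;\sum_{a\ge0}Q^a\;\frac{P_k(H+az,\,z)}{P_k(H,\,z)}\;\frac{1}{\prod_{j=1}^a(H+jz)^{N+1}}\,,
\]
where the quotient is taken in the cohomology of $X$, as explained in Sec.~1. Our main result (Theorem 3.3.1) says that each coefficient is, for large $k$, a rational function of $\lambda=-kz$ and $z$, and that $zI$ lies on the Givental cone of $X$ twisted by the normal bundle with weight $\lambda$. A version with marked points determines the whole genus zero theory with even insertions (Theorem 3.3.2). If $X$ is Calabi--Yau, letting $k\to\infty$ gives the $J$-function (Corollary 3.3.3). In particular, the genus zero invariants of every Calabi--Yau threefold with $b_2=1$ are read off from a single sequence of polynomials in one variable (Corollary 3.3.4). For the quintic $P_k=\prod_{j<k}(5\kappa-jz)$, and one recovers the classical formula.

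The variety $Y_k$ is a closure and carries no virtual class. The link with Gromov--Witten theory is Theorem 2.4.1. It says that replacing the virtual class of the graph space by the class induced from the closure of the bubble-free discs only moves the $J$-function along the Givental cone. We apply this to the blow-up of $\PP^N\times\A^1$ along $X\times0$.

Several ideas come from earlier work. Euler data and their restrictions to fixed components are from [LLY, Gi1]. Iritani [Ir] uses the same blow-up together with restriction to its fixed components, and the substitution $\lambda=-kz$ is familiar from shift operators. Factorization is in the sense of [BD], and our stack of discs is close in spirit to the finite-dimensional models of arc spaces in [Dr]. The family $Y_k$ is of the kind that defines fusion products [FeL]. For flag manifolds, the $J$-function was expressed through Hilbert series of spaces of polynomial curves in [BF]. Closures of loci of smooth domains define reduced invariants in genus one [Zi]. Siebert [Si] writes virtual classes through Segre classes on the space of stable maps, and McLean [Mc] bounds the invariants in terms of the equations of $X$. Neither gives a mirror formula.

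\bigskip\noindent{\bf Outline.}
{\small
\begin{quote}
1. Background and notation.

2. Virtual and reduced cycles on the stack of discs.

\quad 2.1 The stack of discs.

\quad 2.2 A family of factorizable cycles.

\quad 2.3 Cycles that are local at $0$.

\quad 2.4 The reduced series lies on the cone.

3. Mirror principle computation for projective manifolds.

\quad 3.1 The distinguished fixed-point components.

\quad 3.2 The Euler class of the normal bundle.

\quad 3.3 The mirror theorem.

4. Two examples.
\end{quote}}

\section{Background and notation.}

This section fixes conventions, states the results we quote, and defines the Euler data.

\head{$\bullet$ Conventions.}
We work over $\C$, with rational coefficients and even cohomology. We write $S^1$ for the group $\C^\times$ rotating the coordinate $t$ on $\PP^1$, and $z$ for its weight on $T_0\PP^1$. The weight of a coordinate function means the equivariant class of its zero divisor. For a bundle $\nu$ of rank $c$, put $e_\lambda(\nu)=\sum_i\lambda^{c-i}c_i(\nu)$.

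\head{$\bullet$ The Givental cone.} (See [Gi2], [IK: Sec.~2].)
Let $W$ be smooth and projective over an affine variety, with an action of a torus $T$. Put
\[
 L(\tau)\gamma=\gamma+\sum_{(n,\beta)\neq(0,0)}\frac{Q^\beta}{n!}\,
 \ev_{\bullet*}\Big(\frac{\ev_p^*\gamma\,\prod_{i=1}^n\ev_i^*\tau}{z-\psi_\bullet}\cap[\Mb_{0,n+2}(W,\beta)]^{\vir}\Big),
 \qquad J(\tau)=L(\tau)1 ,
\]
where $p,\bullet$ are the two extra marks. We change the sign of $z$ in Givental's definition, so that the cone $\cL_W$ is the union of the spaces $zL(\tau)H_T^*(W)[z]$. Its tangent space along such a space is $L(\tau)H_T^*(W)[z]$. A point of the cone is determined by its part with nonnegative powers of $z$. The cone is preserved by multiplication by $e^{h/z}$ for scalars $h=O(Q)$.

For $X\subset\PP^N$ with normal bundle $\nu$ and hyperplane class $H$, let $\cL_X^\lambda$ be the cone of the theory twisted by $e_\lambda(R\pi_*f^*\nu)^{-1}$ [CG]. Here we set $Q^\beta=Q^{H\cdot\beta}$ and allow Laurent series at $z=0$.

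\head{Fact 1.1 [fixed components].} ([FL: Theorem 3.5(1)]; cf.\ [Br].) {\it Let $W$ be a smooth projective variety with a torus action, and $X$ a fixed component. Restrict a point of $\cL_W$ to $X$ and expand it at $z=0$. The result lies on the cone of $X$ twisted by the inverse Euler class of $N_{X/W}$, over the Novikov ring of $W$.}

\head{$\bullet$ Mapping stacks and intersection theory.}

\head{Fact 1.2 [mapping stacks].} ([HLP: Theorem 5.1.1].) {\it Let $Z\to S$ be proper and of finite Tor-amplitude, with $S$ of finite type over $\C$, and let $U$ be a smooth variety. Then the derived stack of maps from the fibres of $Z$ to $U$ is algebraic and locally almost of finite presentation over $S$.} Its relative tangent complex at $f$ is $R\Gamma(Z,f^*T_U)$.

\medskip
A quasi-smooth morphism $r$ has a virtual pull-back $r^!$ [Ma, Kh]. It is compatible with composition, base change, proper push-forward, Gysin maps and specialization, and it is the flat pull-back when $r$ is smooth. Cycles always live on classical truncations.

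\head{Fact 1.3 [equivariant Chow groups].} ([Bri: Theorem 2.1].) {\it For a torus acting on a variety, the equivariant Chow group is generated, over the equivariant cohomology of a point, by the invariant subvarieties $Y$. The relations are $[\mathrm{div}\,h]=\chi\,[Y]$, for rational functions $h$ on $Y$ of weight $\chi$.}

\head{$\bullet$ The Euler data of a projective manifold.}
Let $X\subsetneq\PP^N=\PP(V)$ be smooth and connected, of codimension $c$, and cut out by forms of degree $\ell$. Let $V_D$ be the space of $V$-valued polynomials of degree at most $D$, and identify $\A^k$ with the monic polynomials $g$ of degree $k$. For $D\ge k-1$, define
\[
 Y_{k,D}=\overline{\{(g,x)\;:\;g\text{ has distinct roots }t_1,\dots,t_k,\ \ x(t_i)\in\widehat X\}}\;\subset\;\A^k\times V_D .
\]
This variety is irreducible of codimension $ck$. Division by $g$ shows that it is the product of $Y_k:=Y_{k,k-1}$ with an affine space.

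Give the roots of $g$ weight $z$, and the coefficient of $t^m$ in $x$ weight $\kappa-mz$. The equivariant class of $Y_k$ is its multidegree $P_k(\kappa,z)$.

The $S^1$-fixed components of $\A^k\times\PP(V_D)$ are $\PP_a=\{t^k\}\times t^a\PP(V)$. Every equation $f$ of $X$ satisfies $f(x)\equiv0\bmod g$ on $Y_{k,D}$. So for $k>\ell a$, the projectivization of $Y_{k,D}$ meets $\PP_a$ inside $X$. Its refined Gysin pull-back to $\PP_a$ is therefore a class
\[
 \Omega_{k,a}\in H^*(X)[z],\qquad\text{with}\qquad i_*\Omega_{k,a}=P_k(H+az,z)\ \text{ in } H^*(\PP^N)[z].
\]
It does not depend on $D$. We shall see that $\Omega_{k,0}=\prod_{j=1}^{k-1}e_{-jz}(\nu)$ for large $k$, which is invertible once $z$ is. The quotient in the Introduction means $\Omega_{k,a}/\Omega_{k,0}$.

\section{Virtual and reduced cycles on the stack of discs.}

We construct a stack that remembers the bubbles of a parametrized rational curve and forgets the rest. On this stack we interpolate between the virtual class and the closure of the bubble-free locus.

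\subsection{The stack of discs.}

Let $U$ be a smooth $T$-variety, projective over an affine variety. Measure curve classes by an ample class.

Let $\fM_n$ be the stack of genus zero nodal curves $C$ with the following data:
\begin{itemize}
\item a map $C\to\PP^1$ of degree one, which is an isomorphism near $\infty$;
\item $n$ marked points lying over $\A^1$;
\item an effective curve class, called the {\it weight}, on each contracted component, such that components of weight zero have at least three special points.
\end{itemize}
The main component has no weight. A {\it tree} is a one-dimensional fibre of $C\to\PP^1$. Let $\fM_n^p$ be the same stack with one more mark $p$, lying over $0$. Both stacks are smooth. All statements below are made on the open substacks where the total weight is bounded.

Each node cuts off a subtree, with some weight $\beta$ and some set of marks $B$. The subtrees of type $(\beta,B)$ sweep out a Cartier divisor $D_{\beta,B}$ in the universal curve. For an integer $M$, called the {\it level}, put
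\[
 Z_M=M\Big(\sum_{\beta,B}(\deg\beta+|B|)^2\,D_{\beta,B}+\sum(\text{marked sections})\Big).
\]
The degree of $\cO(-Z_M)$ on a contracted component is the coefficient of the subtree starting there, minus the coefficients of the subtrees and marks attached to that component. By stability this degree is at least $M$.

The {\it stack of discs} $\fS_n(U)$, or $\fS_n^p(U)$, parametrizes a curve $C$ as above and a map $f:Z_M\to U$ that sends each contracted component to a curve whose class is its weight. The divisor $Z_M$ is proper of Tor-amplitude at most one over the base, so Fact 1.2 applies. The classical truncation is an Artin stack of finite type with affine stabilizers.

\head{Lemma 2.1.1 [change of level, factorization, gluing].} {\it For $M$ large, the following hold.
\begin{itemize}
\item[\rm(1)] The maps that lower the level to $M$ are smooth and surjective with irreducible fibres. If $T_U$ is globally generated, the stack of discs is smooth.
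\item[\rm(2)] Two discs whose divisors $Z_M$ lie over disjoint subsets of $\A^1$ can be merged. This defines an \'etale morphism
\[
 \mu:(\fS_{n_1}\times\fS_{n_2})^{\rm disj}\longrightarrow\fS_{n_1+n_2},
\]
and likewise with the mark $p$ in the first factor.
\item[\rm(3)] Let $\fS^\partial\to\fS^p_n$ be the finite morphism given by choosing a node that cuts off a subtree of type $(\beta,B\cup\{p\})$. Gluing defines a smooth morphism
\[
 \Mb_{0,B\cup\{p,\bullet\}}(U,\beta)\times_U\fS^p_{n-|B|}\longrightarrow\fS^\partial ,
\]
where the level on the left is taken sufficiently larger than $M$.
\end{itemize}}

\pf In (1) and (3), the relative obstruction space is $H^1$ of a quotient of $f^*T_U(-Z_M)$ supported on the trees and on finitely many fat points. It vanishes for large $M$, because $f^*T_U$ ranges over a bounded family and $\cO(-Z_M)$ has degree at least $M$ on each contracted component. Raising the level by one is a square-zero extension, so the same vanishing gives surjectivity in (1). The fibres are towers of torsors under vector bundle stacks, hence irreducible. If $T_U$ is globally generated, then $H^1(Z_M,f^*T_U)=0$. For (2), deformations of $C\to\PP^1$ and of $f$ are local over $\PP^1$. \qed

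\medskip
From now on the level is large, and we identify a cycle with its pull-backs to higher levels.

Let $G_{n,\beta}(U)$ be the space of genus zero stable maps to $U\times\PP^1$ of class $(\beta,1)$, with $n$ marks over $\A^1$, a mark $p$ over $0$, and no tree over $\infty$. Restriction to $Z_M$ gives a quasi-smooth morphism
\[
 r:G_{n,\beta}(U)\longrightarrow\fS^p_n(U),
\]
with relative tangent complex $R\Gamma(C,f^*T_U(-Z_M))$. The $S^1$-fixed locus of $G_{n,\beta}(U)$ is $\Mb_{0,n+2}(U,\beta)$, and smoothing its node has weight $z-\psi$. This locus is proper over $U$, so the push-forward $\ev_{\infty*}$ is defined by localization.

\subsection{A family of factorizable cycles.}

Let $P'$ be a product of projective spaces and an affine space, with a linear $T$-action. Let $W\subset P'$ be a smooth connected closed invariant subvariety, with normal bundle $\nu'$. Assume that $H_T^*(W)$ is free over $H_T^*(\mathrm{pt})$. Curve classes in $W$ are recorded by their images in $P'$.

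Let $\fS^{\red}\subset\fS^p_n(W)$ be the closure of the locus without trees. Our aim is to compare $r^![\fS^{\red}]$ with the virtual class. We first represent both by actual cycles.

Put $U=\PP(\nu'\oplus\cO)\supset\Tot\nu'\supset W$, and let $\mathrm{pr}:U\to W$ be the projection. The bundle $\cR=(\nu'\oplus\cO)/\cO(-1)$ is globally generated and has a section cutting out $W$ transversally. So
\[
 \Theta=e(\pi_*f^*\cR)
\]
is a class on $G_{n,\beta}(U)$ localized on $G_{n,\beta}(W)$.

Deform $P'$ to the normal cone $\Tot\nu'$. The fundamental cycle of the smooth stack $\fS(P')$ specializes to a cycle on $\fS(\Tot\nu')$. Write its closure in $\fS(U)$ as $\sum_Cm_C[C]$. Let $\sharp(C)$ be the number of trees of nonzero weight at the generic point of the component $C$, and put
\[
 \fB_u=\sum_C u^{\sharp(C)}\,m_C\,[C].
\]
This is defined for each $n$, with or without the mark $p$.

\head{Lemma 2.2.1 [interpolation].} {\it
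\begin{itemize}
\item[\rm(1)] $\mu^*\fB_u=\fB_u\times\fB_u$.
\item[\rm(2)] Where all trees have weight zero, $\fB_u$ is the fundamental cycle.
\item[\rm(3)] $\Theta\cap r^!\fB_1=[G_{n,\beta}(W)]^{\vir}$ and $\Theta\cap r^!\fB_0=r^![\fS^{\red}]$.
\end{itemize}}

\pf (1) Specialization and closure commute with \'etale pull-back and with products. This proves the case $u=1$. The components of a product are the products of components, and $\sharp$ is additive on them.

(2) On this locus the family of stacks of discs is smooth over the deformation parameter.

(3) The class $\Theta$ only sees the open set $G_{n,\beta}(\Tot\nu')=\Tot\pi_*f^*\nu'$, where it is intersection with the zero section. Since $r^!$ commutes with specialization, $r^!\fB_1$ is there the normal cone of $G_{n,\beta}(W)$ in the smooth stack $G_{n,\beta}(P')$. Its intersection with the zero section is the virtual class (cf.\ [KKP]).

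By (2), $\fB_0$ is the closure of the locus without trees. The map $\fS(\Tot\nu')\to\fS(W)$ is smooth because $\nu'$ is globally generated. So over $\Tot\nu'$ the cycle $\fB_0$ is the pull-back of $\fS^{\red}$, and intersecting with the zero section undoes this pull-back. \qed

\medskip
For $\tau,\gamma\in H_T^*(W)$, define
\[
 L_u(\tau)\gamma=\sum_{n,\beta}\frac{Q^\beta}{n!}\;\mathrm{pr}_*\ev_{\infty*}\Big(\ev_p^*\gamma\prod_{i=1}^n\ev_i^*\tau\cdot\Theta\cap r^!\fB_u\Big).
\]
The formula also makes sense for $\gamma\in H_T^*(U)$, and then depends only on $\gamma|_W$. By Lemma 2.2.1 and localization, $L_1=L$. Moreover $L_u=e^{\tau/z}$ at $Q=0$. Put
\[
 \Lambda=H_T^*(\mathrm{pt})[u,z][[Q,\tau]],\qquad \cT=L_u(\tau)\big(H_T^*(W)\otimes_{H_T^*(\mathrm{pt})}\Lambda\big).
\]
No negative powers of $z$ are allowed in $\Lambda$.

\subsection{Cycles that are local at $0$.}

Let $\cA\to U$ be a projective morphism of $T$-varieties, with trivial $S^1$-action. Fibre products with $\fS^p_n=\fS^p_n(U)$ are taken over $\ev_p$.

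\head{Definition 2.3.1 [local cycle].}
A {\it local cycle} over $\cA$ is a sequence $\zeta=(\zeta_n)$ of cycles on $\cA\times_U\fS^p_n$, with coefficients in $\Q[u]$. They must be invariant under $S^1\times T$ and under permutations of the $n$ marks, and satisfy
\[
 \mu^*\zeta_{n_1+n_2}=\zeta_{n_1}\times\fB_u .
\]
For $\omega\in H_T^*(\cA)$, put
\[
 \langle\zeta,\omega\rangle=\sum_{n,\beta}\frac{Q^\beta}{n!}\;\mathrm{pr}_*\ev_{\infty*}\Big(\omega\prod_{i=1}^n\ev_i^*\tau\cdot\Theta\cap r^!\zeta_n\Big).
\]
We also allow one extra mark $q$ that lies over $0$ on the support of $\zeta$ and carries a fixed cohomology class.

\medskip
Thus a local cycle may be arbitrary at $0$, but agrees with $\fB_u$ elsewhere.

\head{Proposition 2.3.2 [no poles].} {\it For every local cycle, $\langle\zeta,\omega\rangle\in\cT$.}

\pf We prove this modulo increasing powers of the ideal $(Q,\tau)$, for all $\cA,\zeta,\omega$ at once. At each order only finitely many components matter. Assume first that there is no extra mark.

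Stratify $\fS^p_n$ by the type of the tree over $0$. The type is {\it trivial} if there is no such tree. Through $\mu$, each stratum is a product of two factors. The first is a {\it pure} stratum, in which all trees and marks lie over $0$. The second is the open stack of discs with no tree or mark over $0$.

For an invariant cycle $Z$ in $\cA\times_U(\text{pure stratum})$, let $Z\star\fB$ be the closure of $Z\times\fB_u$, summed over the ways of distributing the marks. It is a local cycle by Lemma 2.2.1(1). Applying Definition 2.3.1 at the generic point of each component shows that every local cycle is a sum of cycles $Z\star\fB$. We treat these in three steps.

\medskip\noindent{\it Step 1: nontrivial type $(\beta,B\cup\{p\})$.}
The cycle $Z\star\fB$ is the push-forward of its closure in $\cA\times_U\fS^\partial$. Pull that closure back by the smooth gluing map of Lemma 2.1.1(3). We obtain a local cycle $\zeta'$ over
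\[
 \cA'=\cA\times_U\Mb_{0,B\cup\{p,\bullet\}}(U,\beta),
\]
which maps to $U$ by $\ev_\bullet$. We may push forward to the coarse space of $\cA'$.

The pull-back of $\fS^\partial$ to the graph space consists of the fibre products $\Mb_{0,B\cup\{p,\bullet\}}(U,\beta)\times_UG_{n-|B|,\beta'}(U)$. Their map to $\fS^\partial$ is $\mathrm{id}\times r$ followed by gluing. On them, $\Theta$ is the product of the class $\Theta$ of the second factor with the Euler class of $H^0(f^*\cR(-\bullet))$ on the first. By base change and functoriality of $r^!$,
\[
 \langle Z\star\fB,\omega\rangle=\frac{Q^\beta}{|B|!}\,\langle\zeta',\omega'\rangle,\qquad
 \omega'=\omega\cdot e\big(H^0(f^*\cR(-\bullet))\big)\prod_{i\in B}\ev_i^*\tau .
\]
By stability, $\beta\ne0$ or $B\neq\emptyset$. So the right side has a factor in $(Q,\tau)$, and the induction hypothesis applies. We may therefore work modulo local cycles of nontrivial type.

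\medskip\noindent{\it Step 2: moving a cycle of trivial type.}
The pure stratum of trivial type is a jet scheme $\mathcal J$ of $U$, which is a tower of affine bundles over $U$. Let $Y\subset\cA\times_U\mathcal J$ be an invariant subvariety, and $h$ a rational function of weight $\chi$ on $Y$. Then $h$ is also a rational function on each component of $Y\star\fB$, and its divisor there represents $\chi\,(Y\star\fB)$.

This divisor is a local cycle, since taking divisors commutes with $\mu^*$. Its part of trivial type is $(\mathrm{div}\,h)\star\fB$. By Fact 1.3, modulo the terms of Step 1, $\langle Z\star\fB,\omega\rangle$ depends only on the class of $Z$ in
\[
 A_*^{S^1\times T}(\cA\times_U\mathcal J)=A_*^T(\cA)[z].
\]
Since $\cT$ is a $\Lambda$-module, we may assume that $Z$ is the preimage of an invariant subvariety of $\cA$. Replacing $\cA$ by that subvariety, we may assume $Z=\cA\times_U\mathcal J$.

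\medskip\noindent{\it Step 3: comparison with an insertion.}
Let $\gamma\in H_T^*(U)$ be the push-forward of $\omega\cap[\cA]$. Inserting $\gamma$ at $p$ is the same as pulling back $[\cA]\times\fB_u$ along the diagonal of $U$ and inserting $\omega$. This Gysin pull-back is the intersection of a normal cone in the bundle $T_U$ with the zero section.

Let $\zeta'$ be the closure of that cone, regarded as a cycle over $\cA'=\PP(T_U\oplus\cO)\to\cA$. It is local, because normal cones commute with \'etale pull-back and with products. Let $\omega'$ be $\omega$ times the top Chern class of the tautological quotient bundle on $\cA'$. Then
\[
 L_u(\tau)\gamma=\langle\zeta',\omega'\rangle .
\]
On the stratum of trivial type we have $\fB_u=[\mathcal J]\times\fB_u$, by Lemma 2.2.1, and $\mathcal J\to U$ is smooth. So the cone there is the whole bundle, and the part of $\zeta'$ of trivial type is $(\cA'\times_U\mathcal J)\star\fB$. By the projection formula, this part contributes $\langle Z\star\fB,\omega\rangle$. Hence $\langle Z\star\fB,\omega\rangle$ equals $L_u(\tau)\gamma$ up to terms of Step 1. This completes the induction.

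\medskip
If there is an extra mark, the tree over $0$ contains $p$ and $q$ and is never trivial. The computation of Step 1 then reduces the claim to the case already proved. \qed

\subsection{The reduced series lies on the cone.}

Define the {\it reduced series} by $I^{\red}(\tau)=L_0(\tau)1$. By Lemma 2.2.1(3), it is the $J$-function with the virtual class of the graph space replaced by $r^![\fS^{\red}]$.

\head{Theorem 2.4.1 [reduced mirror theorem].} {\it There are $\tau'=\tau+O(Q)$ and an operator $R=1+O(Q)$, polynomial in $z$ at each order, such that $L_0(\tau)=L(\tau')R$. In particular, $zI^{\red}(\tau)$ lies on $\cL_W$.}

\pf Write $\tau=\sum\tau^i\phi_i$ in a basis. We first show that
\begin{equation}\label{ode}
 z\,\partial_{\tau^i}L_u=L_u\,B_i,\qquad z\,\partial_uL_u=L_u\,A,
\end{equation}
for matrices $A,B_i$ with entries in $\Lambda$.

The derivative $\partial_{\tau^i}L_u\gamma$ is the sum defining $L_u\gamma$ with an extra mark $q$ carrying $\phi_i$. The position $\xi\in\A^1$ of $q$ is a function of weight $z$. Write $\fB_u=\fB'+\fB''$, where $\fB''$ consists of the components on which $\xi$ vanishes identically. Then $z\,\fB_u$ is equivalent to $\mathrm{div}_{\fB'}(\xi)+z\,\fB''$. Both $\mathrm{div}_{\fB'}(\xi)$ and $\fB''$ are local cycles over $\cA=U$, with $\omega=\gamma$. So Proposition 2.3.2 gives the first equation.

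For the second, let $C$ be a component of $\fB_1$. Let $\widetilde C\subset\fS^p_n\times\A^1$ be the closure of the set of pairs formed by a general point of $C$ and the position $\xi$ of one of its trees of nonzero weight. The map $\widetilde C\to C$ is proper of degree $\sharp(C)$. Hence
\[
 \mathfrak P=\sum_{\sharp(C)>0}u^{\sharp(C)-1}m_C[\widetilde C]
\]
pushes forward to $\partial_u\fB_u$. Where the second disc stays away from $\xi$, we have $\mu^*\mathfrak P=\mathfrak P\times\fB_u$. As before, $z\,\mathfrak P$ is equivalent to a combination of cycles supported on $\xi=0$, and these are local. This proves (\ref{ode}).

Equality of mixed partial derivatives shows that the matrices $A|_{z=0}$ and $B_i|_{z=0}$ all commute. At $Q=0$ we have $A=0$ and $B_i=\phi_i\cup$. So the vectors $B_i|_{z=0}1$ form a basis, and there are unique $v^i(u,\tau)=O(Q)$ with
\[
 A|_{z=0}\,1=\sum_i v^iB_i|_{z=0}\,1 .
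\]
The operator $(A-\sum v^iB_i)|_{z=0}$ kills $1$ and commutes with every $B_j|_{z=0}$. It therefore kills a basis. Thus $A-\sum v^iB_i$ is divisible by $z$.

Solve $d\tau^i/du=-v^i(u,\tau(u))$ with $\tau(0)=\tau$, order by order in $Q$. The solution is polynomial in $u$ at each order. Along it,
\[
 \frac{d}{du}L_u(\tau(u))=L_u(\tau(u))\cdot z^{-1}\Big(A-\sum v^iB_i\Big),
\]
and the last factor is $O(Q)$ with no negative powers of $z$. Integrating from $0$ to $1$ proves the theorem, with $\tau'=\tau(1)$. \qed

\section{Mirror principle computation for projective manifolds.}

We return to $X\subset\PP^N$. Let $W$ be the blow-up of $\PP^N\times\A^1$ along $X\times0$, with exceptional divisor $E=\PP(\nu\oplus\cO)$. Let $T=\C^\times$ act so that the coordinate $\eta$ on $\A^1$ has weight $-\lambda$. Then $X=\PP(\cO)\subset E$ is a fixed component. Its normal bundle is the sum of $\nu$ with weight $\lambda$ and $\cO$ with weight $-\lambda$.

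The divisors $H$ and $\ell H-E$, together with $\eta$, embed $W$ equivariantly in a product of two projective spaces and $\A^1$. So Sec.~2 applies. We write curve classes as $(a,m)=(H\cdot\beta,E\cdot\beta)$, and
\[
 I^{\red}(\tau)|_X=\sum_{n,a,m}\frac{Q^{(a,m)}}{n!}\,I^{(n)}_{a,m}(\tau),
\]
where $I^{(n)}_{a,m}(\tau)$ has degree $n$ in $\tau$. By localization it is rational in $\lambda$ and $z$.

\subsection{The distinguished fixed-point components.}

We now build a family of curves that is smooth over the stack of discs and maps to $Y_{k,D}$. Fix $a,m,n$. Let $\cG$ be the Deligne--Mumford stack of the following data:
\begin{itemize}
\item a curve $C\in\fM^p_n$ and a monic polynomial $g$ of degree $k$;
\item a line bundle of total degree $D$ on $C$, with a nonzero $V$-valued section $x$ taken up to isomorphism, whose base points avoid the trees, the marks and the roots of $g$;
\item a lift $f$ of $([x],g)$ to $W$, defined away from $\infty$ and the base points, which is compatible with the weights and has $\deg f^*E=k+m$.
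\end{itemize}
The group $S^1$ acts by rotating $t$ and rescaling $g$ to keep it monic. Restriction to $Z_M$ gives a morphism $\cG\to\fS^p_n(W)$, which is equivariant if we set
\[
 \lambda=-kz .
\]

The {\it distinguished locus} $F\subset\cG$ is defined by three conditions. First, $g=t^k$. Second, there is only a tree over $0$, of class $(a,m)$, and it contains all the marks. Third, the main component is a constant $y\in X$, with a base point of order $D-a$ at $\infty$.

Choose local coordinates $(y,w)$ on $\PP^N$ with $X=\{w=0\}$. Then $(y,\,w'=w/\eta,\,\eta)$ are coordinates on $W$ near $X$, and the main component lifts to $t\mapsto(y,0,t^k)$. Thus
\[
 F=\Mb_{0,n+2}(W,(a,m))\times_WX .
\]
When $(a,m,n)=(0,0,0)$ there is no tree, and $F=X$.

\head{Lemma 3.1.1 [free jets].} {\it For $k\gg0$ and $D\gg k$, the morphism $\cG\to\fS^p_n(W)$ is smooth along $F$.}

\pf The relative obstruction space is $H^1$ of the deformation sheaf twisted by $-Z_M$. On the tree this sheaf is $f^*T_W(-Z_M)$, which is as positive as we need.

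On the main component, $\delta\eta$ is an arbitrary polynomial of degree less than $k$. The deformation $\delta x$ is a polynomial of degree at most $D-a$, subject only to $\delta w=t^k\delta w'$. Modulo torsion at $\infty$, the deformation sheaf is therefore a sum of line bundles of degrees $k-1$, $D-a$ and $D-a-k$. The multiplicity of $Z_M$ at $0$ does not depend on $k$ or $D$. So $H^1$ vanishes. \qed

\medskip
Let $\cG^{\red}$ be the closure of the locus without trees. By the lemma, near $F$ it is the pull-back of $\fS^{\red}$.

\head{Corollary 3.1.2 [support].} {\it If $m>0$, then $I^{(n)}_{a,m}=0$.}

\pf On a curve without trees, $f^*E\le\mathrm{div}\,g$, so $\deg f^*E\le k$. Hence $\cG^{\red}$ is empty, and the image of $F$ in $\fS^p_n(W)$ misses $\fS^{\red}$. For large $k$, the function $t^k$ vanishes on the part of $Z_M$ in the main component. So the image of $F$ is also the image of the part of the $S^1$-fixed locus of $G_{n,(a,m)}(W)$ lying over $X$. The class that computes $I^{(n)}_{a,m}$ therefore has empty support. \qed

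\subsection{The Euler class of the normal bundle.}

From now on $m=0$. For a curve without trees, the condition $f^*E=\mathrm{div}\,g$ says that $[x]$ maps the scheme $\{g=0\}$ into $X$. Since $X$ is smooth and connected, the space of such curves is smooth over $\A^k$ with irreducible fibres. So $\cG^{\red}$ is irreducible.

Let
\[
 Y^{(n)}\subset\A^k\times\PP(V_D)\times(\A^1\times W)^n
\]
be the closure of the set of $(g,x,(\xi_i,w_i)_{i\le n})$, where $(g,x)$ is general in $Y_{k,D}$ and $w_i\in W$ is the value of $([x],g)$ at $t=\xi_i$. Contracting trees to base points gives a birational morphism $\varphi:\cG^{\red}\to Y^{(n)}$.

Let $\iota$ be the inclusion of $\PP_a\times0$ in $\A^k\times\PP(V_D)\times\A^n$. For $\tau\in H_T^*(W)$, with $\lambda=-kz$, define
\[
 \Omega^{(n)}_{k,a}(\tau)=\text{push-forward to $X$ of }\ \tau^{\otimes n}\cap\iota^![Y^{(n)}].
\]
Thus $\Omega^{(0)}_{k,a}=\Omega_{k,a}$.

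\head{Proposition 3.2.1 [Euler data].} {\it For fixed $a,n$ and all large $k$,
\[
 \Omega^{(n)}_{k,a}(\tau)=z^n\prod_{j=1}^a(H+jz)^{N+1}\prod_{j=1}^{k-1}e_{-jz}(\nu)\cdot I^{(n)}_{a,0}(\tau)\Big|_{\lambda=-kz}.
\]}

\pf {\it Step 1: the fibre over $\PP_a\times0$.}
Consider a point of $\cG^{\red}$ over $\PP_a\times0$. Its polynomial $t^ay$ has base points only at $0$ and $\infty$, and $y\in X$. So its only tree lies over $0$, has $H$-degree $a$, and contains all marks. The main component has $E$-degree $k$, so the tree has class $(a,0)$. The point therefore lies in $F$.

\medskip\noindent{\it Step 2: $\varphi_*\iota^![\cG^{\red}]=\iota^![Y^{(n)}]$.}
The map $\varphi$ need not be proper, but $F$ is proper. Take a point of $Y^{(n)}$ over a discrete valuation ring, whose generic point lies where $\varphi$ is an isomorphism and whose closed point lies over $\PP_a\times0$. After a finite base change it lifts to $\cG^{\red}$: take the stable limit of the graph, and contract the tree over $\infty$ to a base point. The lift is unique. Indeed, by Step 1 any limit has no base point over $\A^1$, so it agrees there with the stable limit.

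Now deform source and target to the normal cones of the preimages of $\PP_a\times0$. The induced birational map is proper on the special fibres. By the lifting property it is also proper over the generic points of the special fibre of the target. Hence one normal cone pushes forward to the other, as in [Fu: Proposition 4.2], and the equality follows.

\medskip\noindent{\it Step 3: localization along $F$.}
Write $\Mb=\Mb_{0,n+2}(W,(a,0))$. Near $F$, the divisor in $\cG$ where the node at $0$ persists is $\Mb\times_W\mathcal S$. Here $\mathcal S$ is the space of main components of degree $D-a$. By the description in Lemma 3.1.1, $\mathcal S$ is smooth near $X$, and
\[
 e(N_{X/\mathcal S})=\frac{k!\,z^k\,\prod_{j=1}^{D-a}(H-jz)^{N+1}}{\prod_{j=1}^{k-1}e_{-jz}(\nu)}\,.
\]
The factor $k!\,z^k$ comes from $\delta g$, and the other factor in the numerator from $\delta x$. The denominator expresses that $\delta w$ is divisible by $t^k$.

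Restrict $[\fS^{\red}]$ by the Gysin map to the corresponding boundary divisor. Pull the result back, by Lemma 2.1.1(3), to $\Mb\times_W\mathcal J$, where $\mathcal J$ is now a jet scheme of $W$. By homotopy invariance it comes from a class $\alpha\in A_*^T(\Mb)[z]$. The boundary divisors of both $\cG$ and $G_{n,(a,0)}(W)$ map to $\Mb\times_W\mathcal J$ over $\Mb$. So the same class $\alpha$ computes the restrictions of $[\cG^{\red}]$ and of $r^![\fS^{\red}]$ to these divisors.

For the graph space this gives
\[
 I^{(n)}_{a,0}(\tau)=\ev_{\bullet*}\Big(\frac{\prod_i\ev_i^*\tau\cap\alpha}{z-\psi}\Big)\Big|_X .
\]
On the $T$-fixed loci of $\Mb$, the weights of $\psi$ are finitely many rational multiples of $\lambda$. So $z-\psi$ stays invertible at $\lambda=-kz$ when $k$ is large. The contribution of $F$ to the localization of $\prod_i\ev_i^*\tau\cap[\cG^{\red}]$, pushed forward to $X$, is therefore
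\[
 I^{(n)}_{a,0}(\tau)\big|_{\lambda=-kz}\,\big/\,e(N_{X/\mathcal S}).
\]
When there is no tree, the same holds with $I^{(0)}_{0,0}=1$.

To obtain $\iota^!$, multiply by the Euler class of the normal bundle of $\iota$, which is
\[
 z^n\cdot k!\,z^k\prod_{j=1}^a(H+jz)^{N+1}\prod_{j=1}^{D-a}(H-jz)^{N+1}.
\]
Together with Step 2, this gives the formula. \qed

\medskip
The case $a=n=0$ gives the value of $\Omega_{k,0}$ announced in Sec.~1.

\subsection{The mirror theorem.}

\head{Theorem 3.3.1 [mirror theorem for projective manifolds].} {\it Let $X\subsetneq\PP^N$ be any smooth connected projective variety. For each $a\ge0$ there is a unique $I_a(\lambda,z)\in H^*(X)\otimes\Q(\lambda,z)$, homogeneous of degree $-(N+1)a$, such that
\[
 I_a(-kz,z)=\frac{\Omega_{k,a}}{\Omega_{k,0}\,\prod_{j=1}^a(H+jz)^{N+1}}
\]
for all sufficiently large $k$. The series $z\sum_aQ^aI_a(\lambda,z)$, expanded at $z=0$, lies on $\cL_X^\lambda$.}

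\pf Put $I_a=I^{(0)}_{a,0}$. It has degree $-c_1(W)\cdot(a,0)=-(N+1)a$. The displayed formula is Proposition 3.2.1, and it determines a homogeneous rational function.

By Theorem 2.4.1, $zI^{\red}(\tau)$ lies on $\cL_W$. Apply Fact 1.1 to the blow-up of $\PP^N\times\PP^1$ along $X\times0$, with the Novikov variable of $\PP^1$ set to zero. It shows that $zI^{\red}(\tau)|_X$ lies on the cone of $X$ twisted by $N_{X/W}$. In genus zero, the trivial summand of $N_{X/W}$ only rescales the pairing and the invariants by a common constant. So this cone is $\cL_X^\lambda$, over the Novikov ring of $W$.

By Corollary 3.1.2, only monomials $Q^{(a,m)}$ with $m\le0$ occur, and curves in $X$ have $m=0$. On series in these monomials, setting those with $m<0$ to zero is a ring homomorphism, and it preserves the cone. Hence
\begin{equation}\label{big}
 z\sum_{a,n}\frac{Q^a}{n!}\,I^{(n)}_{a,0}(\tau)\ \in\ \cL_X^\lambda .
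\end{equation}
Now put $\tau=0$. \qed

\head{Theorem 3.3.2 [all genus zero invariants].} {\it The classes $\Omega^{(n)}_{k,a}$ determine all genus zero descendant Gromov--Witten invariants of $X$ with even insertions, by Birkhoff factorization and a change of variables.}

\pf Let $j:E\to W$ be the inclusion and $\rho:E\to X$ the projection. For $\sigma\in H^*(X)$, take $\tau=-\lambda^{-1}j_*\rho^*\sigma$, so that $\tau|_X=\sigma$. Then (\ref{big}) is a family $zI(\sigma)$ on $\cL_X^\lambda$ with $I(\sigma)=e^{\sigma/z}+O(Q)$. Proposition 3.2.1 computes it from the $\Omega^{(n)}_{k,a}$.

The vectors $z\,\partial I/\partial\sigma^i$ lie in the tangent space to the cone. So the matrix they form is $L^\lambda(\sigma')R(z)$. Here $L^\lambda=1+O(z^{-1})$ is the twisted fundamental solution, $R=1+O(Q)$ is a power series in $z$, and $\sigma'=\sigma+O(Q)$. Such a factorization is unique and is found order by order. It gives $L^\lambda$, and then $\sigma'$ from $L^\lambda1=1+\sigma'/z+\cdots$.

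Inverting $\sigma\mapsto\sigma'$ gives $L^\lambda$ at all parameters, and hence the twisted cone. The divisor equation separates curve classes of equal degree, modulo torsion. Finally, the untwisted invariant of class $\beta$ is the coefficient of $\lambda^{-c-c_1(\nu)\cdot\beta}$ in the twisted one. \qed

\medskip
For Calabi--Yau manifolds the twist disappears in the limit. Put
\[
 \Phi_k=\sum_{a}Q^a\,(-kz)^{(N+1)a}\,\frac{\Omega_{k,a}}{\Omega_{k,0}\,\prod_{j=1}^a(H+jz)^{N+1}}\,,
\]
where each coefficient is defined once $k$ is large. Let $\Phi_k^0$ be the component of $\Phi_k$ in $H^0(X)$.

\head{Corollary 3.3.3 [Calabi--Yau manifolds].} {\it If $c_1(X)=0$, there is $\tau(Q)\in Q\,H^2(X)[[Q]]$ such that, coefficient by coefficient in $Q$,
\[
 \lim_{k\to\infty}\Phi_k/\Phi_k^0=J_X(\tau(Q)).
\]}

\pf Substitute $\lambda^{N+1}Q$ for $Q$. Since $c_1(\nu)=(N+1)H$, the twisted cone becomes a family over $\Q[[\lambda^{-1}]]$ whose special fibre is $\cL_X$. The series $\widetilde I=\sum_aQ^a\lambda^{(N+1)a}I_a$ is homogeneous of degree zero.

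In the part of $z\widetilde I$ with nonnegative powers of $z$, homogeneity allows only one term that is singular at $\lambda=\infty$, namely a scalar multiple of $\lambda$. Choose $h\in Q\,\Q[[Q]]$, order by order, so that this term is absent from $e^{-\lambda h/z}z\widetilde I$. This series is still on the cone and is determined by its nonnegative part. So it has a limit at $\lambda=\infty$.

The limit is a point of $\cL_X$ with nonnegative part $f_0z+f_1$, where $f_0=1+O(Q)$ is a scalar and $f_1\in H^2(X)[[Q]]$. It therefore equals $f_0\,zJ_X(f_1/f_0)$. The component of this $J$-function in $H^0(X)$ is $1$. Dividing by the $H^0$-component removes both $f_0$ and $e^{-\lambda h/z}$. The coefficients of the resulting series are rational in $\lambda/z$ and regular at $\infty$. Put $\lambda=-kz$ and let $k\to\infty$. \qed

\head{Corollary 3.3.4 [Calabi--Yau threefolds].} {\it Let $X\subset\PP^N$ be a Calabi--Yau threefold of degree $\delta$ with $b_2=1$. Let $N_d$ be its genus zero invariant of degree $d$. Put $p_k(s)=P_k(s,1)$ and
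\[
 \phi_k(s)=\sum_aQ^a\,(-k)^{(N+1)a}\,\frac{p_k(s+a)}{p_k(s)\,\prod_{j=1}^a(s+j)^{N+1}}\,.
\]
Then, for some $\tau\in Q\,\Q[[Q]]$,
\[
 \lim_{k\to\infty}\frac{\phi_k(s)}{\phi_k(0)}\;\equiv\;e^{\tau s}\Big(1+\frac1\delta\sum_{d\ge1}N_d\,(Qe^{\tau})^d\,(d\,s^2-2s^3)\Big)\pmod{s^4}.
\]}

\pf The even cohomology is $\Q[H]/H^4$, and $i_*$ is multiplication by $\delta H^{N-3}$. So at $z=1$, the class $\Omega_{k,a}/\Omega_{k,0}$ is $p_k(H+a)/p_k(H)$ modulo $H^4$. By the divisor and dilaton equations, the right side is $J_X(\tau H)$ at $z=1$ and $H=s$. Apply Corollary 3.3.3. \qed

\section{Two examples.}

The first example recovers the known formula for hypersurfaces. The second is not a complete intersection, and it gives an independent check of Theorem 3.3.1.

\head{Example 4.1 [hypersurfaces].}
Let $X=\{f=0\}$ have degree $\ell\le N+1$. Consider the $k$ equations $f(x)\equiv0\bmod g$. At a root of $g$ of multiplicity $m$, the jets that vanish to order exactly $a<m$ and satisfy the equations have codimension
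\[
 (N+1)a+\max(m-\ell a,0)\ \ge\ m .
\]
The zero jet has codimension $(N+1)m$. So the equations define a complete intersection that is flat over $\A^k$, and it equals $Y_k$. Hence $P_k=\prod_{j=0}^{k-1}(\ell\kappa-jz)$, and
\[
 I_a=\frac{\prod_{j=1}^{\ell a}(\ell H+jz)}{\prod_{j=1}^a(H+jz)^{N+1}\;\prod_{j=1}^{\ell a}(\ell H+\lambda+jz)}\,.
\]
For the quintic, $\Phi_k$ tends to $\sum_aQ^a\prod_{j=1}^{5a}(5H+jz)/\prod_{j=1}^a(H+jz)^5$. Corollary 3.3.4 is then the mirror theorem of [Gi1, LLY]. \qed

\head{Example 4.2 [$\PP^1\times\PP^2\subset\PP^5$].}
Here $\widehat X$ is the set of maps $\C^3\to\C^2$ of rank at most one. Consider the Quot-scheme of quotients $\cO^2\to\mathcal F$ of length $k$ on $\A^1$. The pairs $(\mathcal F,x)$ for which $\cO^3\to\cO^2\to\mathcal F$ vanishes form a vector bundle over it, and this bundle maps properly and birationally onto $Y_k$.

Introduce auxiliary weights $\varepsilon_1,\varepsilon_2$ on $\C^2$. The fixed quotients are $\C[t]/t^{k_1}\oplus\C[t]/t^{k_2}$, and localization gives
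\[
 P_k=k!\,z^k\sum_{k_1+k_2=k}\;\frac{\prod_{i}\prod_{m=0}^{k_i-1}(\kappa+\varepsilon_i-mz)^3}{\prod_{i,j}\prod_{m=0}^{k_i-1}(\varepsilon_i-\varepsilon_j+(k_j-m)z)}\,.
\]
Let $h_1,h_2$ be the hyperplane classes of the two factors. Restrict to the fixed $\PP^2\subset X$ on which $\kappa+\varepsilon_2=h_2+az$. Only the terms with $k_2\le a$ survive, because $h_2^3=0$. In the non-equivariant limit, $\varepsilon_1-\varepsilon_2$ becomes $2h_1$. For $a=1$, with $A=2h_1+h_2+\lambda+z$, the two surviving terms give
\[
 I_1=\frac{1}{(h_2+z)^3A^3}+\frac{\lambda\,(2h_1+\lambda+2z)}{(h_1+z)^2A^3(A+z)^3}\,.
\]

On the other hand, $\nu=3\,\cO(2h_1+h_2)-\cO(2h_1)$ in $K$-theory. So [CG] provides a hypergeometric point of $\cL_X^\lambda$. Its coefficient of $Q$ is the same expression, with the first factor $\lambda$ of the second numerator replaced by $2h_1+\lambda+z$. Since $h_1^2=0$, the difference of the two coefficients is
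\[
 -\frac{2h_1+\lambda+2z}{z\,A^3(A+z)^3}\,.
\]
It has only a simple pole at $z=0$. This is exactly the condition for $z(1+QI_1)$ to lie on the cone to first order in $Q$. \qed

\head{Remark 4.3.}
The theorem reduces the genus zero theory to multidegrees, but it does not evaluate them in closed form for a general $X$. Nor have we given an effective bound for how large $k$ must be. Two questions remain open here.
\begin{itemize}
\item[(1)] Do the $I_a$ satisfy a linear recursion of finite order in $a$? For Calabi--Yau manifolds, this would lead toward a Picard--Fuchs equation.
\item[(2)] Is there a version of Theorem 2.4.1, and of the varieties $Y_k$, in higher genus?
\end{itemize}

\end{document}
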